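\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb R}\newcommand{\IZ}{\mathbb Z}\newcommand{\IN}{\mathbb N}
\newcommand{\CZ}{\mathcal Z}\newcommand{\CW}{\mathcal W}\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}\newcommand{\CH}{\mathcal H}\newcommand{\CC}{\mathcal C}
\newcommand{\CS}{\mathcal S}\newcommand{\CF}{\mathcal F}\newcommand{\CD}{\mathcal D}
\newcommand{\eps}{\varepsilon}\renewcommand{\phi}{\varphi}
\newcommand{\cstar}{\ensuremath{\mathrm C^*}}
\newcommand{\dimrok}{\dim_{\mathrm{Rok}}}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\ad}{Ad}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\col}{col}\DeclareMathOperator{\row}{row}\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
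\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{defii}[theoremi]{Definition}
\newtheorem{questioni}[theoremi]{Question}

\title[A Rokhlin-type theorem for flows]{A Rokhlin-type theorem for flows on simple nuclear \cstar-algebras with traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\alpha$ be a flow on a separable, simple, unital, nuclear \cstar-algebra $A$ with an arbitrary trace simplex. We prove that the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item $\alpha$ is strongly outer, $A\rtimes_\alpha\IR$ is simple, and the dual flow fixes every trace on $A\rtimes_\alpha\IR$.
\item $\alpha\otimes\id_\CZ$ has finite Rokhlin dimension, which is then at most one.
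\item $\alpha\otimes\id_\CW$ has the Rokhlin property.
\end{enumerate}
Here $\CZ$ is the Jiang--Su algebra and $\CW$ is the Razak--Jacelon algebra. When $A$ has traces, the $\CW$-stabilizations of these flows are consequently classified up to cocycle conjugacy by the induced flows on the trace simplex. In the monotracial case there is only one. The main new ingredient is a substitute for equivariant property (SI), obtained from the continuous cores of the non-tracial representations of $A$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Uniqueness theorems for group actions traditionally come in two halves. One shows that a sufficiently outer action has a Rokhlin-type property, and one uses this property to compare actions. Szab\'o \cite{Sz19} carried out both steps for strongly outer actions of a bootstrap class of discrete groups on strongly self-absorbing \cstar-algebras. His conjecture that uniqueness holds for all torsion-free amenable groups has since been proved, by Gabe--Szab\'o \cite{GS} in the purely infinite case and by Gardella \cite{Ga} in the finite case.

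For flows on finite \cstar-algebras, the first half has been missing. Kishimoto \cite{Ki96} introduced the Rokhlin property for flows, and Hirshberg--Szab\'o--Winter--Wu \cite{HSWW} relaxed it to finite Rokhlin dimension. Szab\'o \cite{Sz21} classified Rokhlin flows on large classes of \cstar-algebras and raised the following problem.

\begin{questioni}\label{q}
Which natural assumptions on a flow force the Rokhlin property?
\end{questioni}

For the hyperfinite II$_1$-factor, Houdayer--Marrakchi \cite{HM} recently showed that outerness and factoriality of the crossed product suffice. Such a flow is then unique by Masuda--Tomatsu \cite{MT}. For discrete groups, results of this kind are transferred to \cstar-algebras by Matui--Sato's equivariant property (SI); see \cite{MS,Sz19}. For flows no unconditional transfer is possible. A product type flow on a UHF algebra may extend to a Rokhlin flow on the II$_1$-factor, and still it has ground states and KMS states at all temperatures. So the non-tracial representations carry obstructions of their own. We show that, after $\CZ$-stabilization, the ideals and traces of the crossed product detect all of them.

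\begin{defii}\label{def}
A flow $\alpha$ on a simple unital \cstar-algebra $A$ is \emph{totally outer} if
\begin{enumerate}[label=\textup{(O\arabic*)},leftmargin=*]
\item $\alpha_t$ is strongly outer for every $t\neq0$;
\item $A\rtimes_\alpha\IR$ is simple;
\item every densely defined lower semicontinuous trace on $A\rtimes_\alpha\IR$ is invariant under the dual flow.
\end{enumerate}
\end{defii}

If $A$ is monotracial, (O3) says that the crossed product has a unique trace up to scalars. Our main result answers Question~\ref{q} for unital algebras, up to stabilization.

\begin{theoremi}\label{main}
Let $\alpha$ be a flow on a separable, simple, unital, nuclear \cstar-algebra. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\alpha$ is totally outer;
\item $\dimrok(\alpha\otimes\id_\CZ)<\infty$;
\item $\dimrok(\alpha\otimes\id_\CZ)\leq1$;
\item $\alpha\otimes\id_\CW$ has the Rokhlin property.
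\end{enumerate}
In particular, an equivariantly $\CZ$-stable flow has finite Rokhlin dimension if and only if it is totally outer.
\end{theoremi}

We do not assume the UCT, nor anything about the trace simplex or the flow induced on it. Together with \cite{Sz21} we obtain a \cstar-algebraic counterpart of the uniqueness theorem of \cite{MT,HM}.

\begin{theoremi}\label{class}
Let $\alpha,\beta$ be totally outer flows on separable, simple, unital, nuclear \cstar-algebras $A,B$ with traces. Then $\alpha\otimes\id_\CW$ and $\beta\otimes\id_\CW$ are cocycle conjugate if and only if the induced flows on $T(A)$ and $T(B)$ are affinely conjugate. In particular, this always happens when $A$ and $B$ are monotracial.
\end{theoremi}

The stabilization in Theorem~\ref{main} cannot be omitted, even when the algebra itself is $\CZ$-stable; see Example~\ref{ex}. We do not treat non-unital algebras, and we do not claim that the towers in (iii) commute.

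The proof passes through finite families $(v_i)$ of approximately central approximate eigenvectors with $\sum v_i^*v_i\approx1\approx\sum v_iv_i^*$. Their existence is a convex problem, so it can be solved in one covariant representation at a time, in the spirit of \cite{Oz13}. Finite representations are covered by \cite{HM} and classical Rokhlin theorems. The heart of the paper is the properly infinite case. There (O3) produces families of bounded energy whose ranges escape to infinity, and an ideal separation theorem makes them central. Finally, free circular elements merge a family into a single element.

Several ideas are borrowed. Lemma~\ref{res} is a version of the resonance phenomenon discovered in \cite{HM}, and Lemma~\ref{transport} is related to the transitivity theorems of Connes--St{\o}rmer type in that paper. Averaging into a relative commutant follows Marrakchi \cite{Ma}. The use of free coefficients goes back to Haagerup \cite{Ha}, and the two colors arise as in \cite{SWW}.

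Section~\ref{s1} fixes notation and treats finite representations and resonance. Section~\ref{s2} contains the ideal separation theorem, and Section~\ref{s3} deals with properly infinite representations. Theorem~\ref{main} is proved in Section~\ref{s4}. Section~\ref{s5} contains Theorem~\ref{class} and the example.

\section{Preliminaries}\label{s1}

Throughout, $\alpha$ is a flow on a separable, simple, unital, nuclear \cstar-algebra $A$. Traces on \cstar-crossed products are densely defined and lower semicontinuous. We use Arveson spectra and duality for crossed products \cite{Pe}, as well as modular theory and the hyperfiniteness of injective von Neumann algebras \cite{Ta}.

\begin{nota}
For a flow $\beta$ and $f\in L^1(\IR)$ put $\beta_f=\int f(t)\beta_t\,dt$ and $\hat f(p)=\int f(t)e^{ipt}dt$. We write $A(U)$ for the set of elements with spectrum in $U$. The canonical unitaries of a crossed product are $\lambda_t=e^{itH}$, and $\hat\beta_p(\lambda_t)=e^{ipt}\lambda_t$. For compactly supported $g,g'$ one has
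\begin{equation}\label{window}
g(H)xg'(H)=g(H)\beta_f(x)g'(H)\quad\text{if }\hat f=1\text{ near }\supp g-\supp g'.
\end{equation}
A \emph{column} is a countable family $x=(x_i)$ for which $\col(x)=\sum x_i^*x_i$ is bounded. We put $\|x\|=\|\col(x)\|^{1/2}$ and $\row(x)=\sum x_ix_i^*$; the latter may be unbounded. Operations are applied entrywise. By convexity,
\begin{equation}\label{convex}
\col(\beta_f(x))\leq\|f\|_1\,\beta_{|f|}(\col(x)),\qquad\text{and likewise for }\row.
\end{equation}
\end{nota}

\begin{defi}[see \cite{Sz19,HSWW}]
An automorphism is \emph{strongly outer} if it is outer and remains outer on the GNS closure of each invariant tracial state.

For a flow $\beta$ on a separable \cstar-algebra $B$, let $F_\beta(B)$ consist of the bounded central sequences with equicontinuous orbits, modulo those which asymptotically annihilate $B$. One has $\dimrok(\beta)\leq d$ if for each $p\in\IR$ there are normal $x_0,\dots,x_d\in F_\beta(B)$ with $\beta_t(x_j)=e^{ipt}x_j$ and $\sum x_j^*x_j=1$. The case $d=0$ is the \emph{Rokhlin property}.
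\end{defi}

\begin{lemma}\label{dual}
If $\sigma$ is a trace on $A\rtimes_\alpha\IR$ invariant under $\hat\alpha$, then there is a bounded trace $\tau$ on $A$ with $\sigma(ag(H))=\tau(a)\int g$ for $a\in A$ and $g\in C_c(\IR)$.
\end{lemma}
\begin{proof}
Uniqueness of Haar measure gives a positive functional $\tau$ satisfying the formula. Let $a,b$ have compact spectrum, let $g\in C_c^\infty(\IR)$ have integral one, and put $g_n=g(\cdot/n)$. Then $n\,\tau(ab-ba)=\sigma(b[g_n(H),a])$. The commutator has norm $O(1/n)$ and is supported where $|H|=O(n)$. So the right side is bounded, and $\tau(ab)=\tau(ba)$.
\end{proof}

\begin{defi}
A \emph{completion} $(M,\beta)$ of $(A,\alpha)$ is a von Neumann algebra with separable predual containing $A$ as a weakly dense subalgebra, together with a $\sigma$-weakly continuous flow extending $\alpha$. It is \emph{ergodic} if $\beta$ is ergodic on the center $Z(M)$. We write $M_c$ for the \cstar-algebra of elements with norm continuous orbits.
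\end{defi}

\begin{prop}\label{finite}
Assume \textup{(O1)} and \textup{(O3)}. Let $(M,\beta)$ be a finite ergodic completion and $p\in\IR$. Then there are unitaries $u_n\in M$ with $[u_n,a]\to0$ and $\beta_t(u_n)-e^{ipt}u_n\to0$ strongly, for all $a\in M$ and $t\in\IR$.
\end{prop}
\begin{proof}
Suppose first that $M$ is a factor. It is the hyperfinite II$_1$-factor, and $\beta$ is pointwise outer. Cutting the dual trace by a central projection $z\in M\rtimes\IR$ gives a trace on $A\rtimes\IR$. By (O3), $z$ is $\hat\beta$-invariant, hence trivial. By \cite{HM}, a pointwise outer flow on this factor with factorial crossed product has the Rokhlin property, which is the claim.

If $Z(M)=L^\infty(\IR/T\IZ)$, then $\beta$ is induced from the extension $\theta$ of $\alpha_T$ to the GNS closure of an extremal trace. By (O1), $\theta$ is aperiodic. Connes \cite{Co} provides a central sequence of unitaries $w_n$ with $\theta(w_n)-e^{ipT}w_n\to0$. Take $u_n(s)=e^{ips}w_n$ for $0\leq s<T$.

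Otherwise the flow on $Z(M)$ is free. If it is transitive, there is a central unitary eigenvector. If not, it is built under a function over a nonatomic base \cite{Ku}. Choose cross-sections decreasing to a null set, let $r_n$ be the time since the last visit to the $n$-th one, and take $u_n=e^{ipr_n}$.
\end{proof}

\begin{lemma}[cf.\ \cite{HM}]\label{res}
Let $\delta$ be an action of $\IR^d$ on a von Neumann algebra $P$ with fixed point algebra $N$. Suppose that $P$ is generated by $N$ and a strongly continuous family of unitaries $(u_t)_{t\in\IR^d}$ with $\delta_p(u_t)=e^{ip\cdot t}u_t$, and that $\ad u$ is ergodic on $Z(N)$. Let $K$ be the kernel of the action $\gamma_{(t,p)}=\ad u_t\circ\delta_p$ of $\IR^{2d}$ on $N'\cap P$. Then the linear span of $K$ contains a $d$-dimensional subspace on which $t\cdot p$ vanishes.
\end{lemma}
\begin{proof}
The action $\gamma$ is ergodic. So its Arveson spectrum $S$ equals its Connes spectrum and is a closed subgroup, with annihilator $K$. Here we use the pairing $e^{i(t\cdot p'+t'\cdot p)}$.

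For $\psi\in C_c^\infty(\IR^d)$ let $m_\psi$ be the $L^1$-average of $\delta$ satisfying $m_\psi(nu_t)=\psi(t)nu_t$ for $n\in N$. If $z\in N'\cap P$, $z_r=u_rzu_r^*$, and $y\in P$ has compact $\delta$-spectrum, then
\[
y\int\psi(r)z_r\,dr=\int z_r\,m_{\psi(r-\cdot)}(y)\,dr .
\]
Indeed, this is clear for $y=nu_t$, and both sides are normal in $y$ after composing with some $m_\chi$.

Let $(t,p)\in S$. Choose $x_n\in N'\cap P$ of norm one with spectra shrinking to $(t,p)$. Take $y=x_n$, $z=x_n^*$ and $\int\psi(r)e^{-ir\cdot p}dr=1$. The formula gives $\|x_nx_n^*-e^{-it\cdot p}x_n^*x_n\|\to0$, and positivity forces $t\cdot p\in2\pi\IZ$. Thus $t\cdot p$ vanishes on the identity component $S_0$ of $S$. The span of $K$ is $S_0^\perp$, which contains every maximal isotropic subspace through $S_0$.
\end{proof}

\section{Ideals in crossed products}\label{s2}

\begin{theorem}\label{ideal}
Assume \textup{(O1)} and \textup{(O2)}. Let $\delta$ be a flow on a unital \cstar-algebra $D$. Then a nondegenerate representation of $E=(A\otimes D)\rtimes\IR$ is faithful as soon as it is faithful on $D$.
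\end{theorem}
\begin{proof}
An ideal invariant under the dual flow has the form $(A\otimes I)\rtimes\IR$. So it suffices to show that the kernel of every irreducible representation $\pi$ of $E$ is invariant under the dual flow. The algebra $N=\pi(A)'$ is injective, and $\ad\pi(\lambda)$ is ergodic on its center. Replacing $D$ by $N_c$, we have to prove that $\pi$ is faithful.

\textbf{Step 1:} We claim that $\pi$ is faithful on $D\rtimes\IR$. Let $U=[p-\eps,p+\eps]$. If the left ideal generated by $A(U)$ were proper, an invariant state would vanish on it. The spectrum of $H$ in its GNS representation would omit $p$, contradicting (O2). So there is a finite column $a$ over $A(U)$ with $\col(a)\geq1$.

Let $a'$ be the derivative of $e^{-ipt}\alpha_t(a)$ at $0$. The spectral theorem gives $\omega(\col(a'))\leq\eps^2\omega(\col(a))$ for all invariant states $\omega$. Consider $v=(T^{-1/2}\alpha_s(a))_{s\in[0,T]}$, a column indexed by $L^2[0,T]$. For large $T$ we have $\col(v')\leq4\eps^2\col(v)$, and $\col(v)\geq1$ has derivative $O(1/T)$. Normalizing by $\col(v)^{-1/2}$ and letting $\eps\to0$, we get columns $v_n$ with $\sum_iv_{n,i}^*\alpha_t(v_{n,i})\to e^{ipt}$ locally uniformly. Then $\sum_iv_{n,i}^*bv_{n,i}\to\hat\delta_p(b)$ for $b\in D\rtimes\IR$. The kernel of $\pi$ on $D\rtimes\IR$ is therefore $\hat\delta$-invariant, hence zero.

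\textbf{Step 2:} The von Neumann crossed product $P=N\rtimes\IR$ is injective. Extend the map $\pi(D\rtimes\IR)\to P$ to a u.c.p.\ map $\Phi$ on $B(\CH_\pi)$, and put $\Psi=\Phi\circ\pi$. A multiplicative domain argument gives $\Psi(ab)=\phi(a)b$ for $a\in A$ and $b\in D\rtimes\IR$, where $\phi(A)\subset N'\cap P$. The ideal
\[
J=\{x\in E:\Psi(ExE)=0\}
\]
contains $\ker\pi$, and $D$ acts faithfully on $E/J$. We will show that $J=0$.

Let $\kappa_{(t,p)}$ be the automorphism of $E$ given by $\id\otimes\delta_t$ on $A\otimes D$ and by $\lambda_s\mapsto e^{ips}\lambda_s$. With $\gamma$ and $K$ as in Lemma~\ref{res}, we have $\Psi\circ\kappa_k=\gamma_k\circ\Psi$ for $k\in K$. So $J$ is $K$-invariant. By that lemma, $K$ contains a coordinate axis or a lattice of $\IR^2$.

\textbf{Step 3:} If $K\supset0\times\IR$, then $J$ is invariant under the dual flow, so $J=0$. Suppose $K\supset\IR\times0$. Represent $E/J$ faithfully with $\kappa_{(t,0)}$ implemented by a unitary group $w_t$. The covariant pairs $(A,w_t^*\lambda_t)$ and $(D,w_t)$ commute. By (O2) and nuclearity, the products of their integrated forms span a tensor product $(A\rtimes\IR)\otimes Q$. Its multiplier algebra contains $E/J$, on which $\hat\alpha\otimes\id$ induces the dual flow. Again $J=0$.

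\textbf{Step 4:} Suppose that $K$ contains a lattice $\Lambda$. Let $E_0\subset M(E)$ be generated by $A\otimes D$ and the unitaries $\lambda_t$. We first show that $E_0$ acts faithfully on $E/J$. Given a finite sum $x=\sum c_t\lambda_t$, outerness yields a pure state $\omega$ of $A$ inequivalent to $\omega\circ\alpha_t$ for all $t\neq0$ that occur \cite{Ki81,OP}. For a pure state $\omega'$ of $D$, extend $\omega\otimes\omega'$ to $M(E/J)$. The compression of $x$ to the GNS space of $\omega\otimes\omega'$ is $c_0$. Hence $\|c_0\|\leq\|x\|_{M(E/J)}$. Faithfulness follows, since the discrete group $\IR$ is amenable.

Fix $f\in C_c(\IR)_+$ with $f(0)>0$ and a real $g\in C_c^\infty(\IR)$. The sum
\[
\Pi(b)=\sum_{(t,p)\in\Lambda}f(t)\,\kappa_{(t,p)}\big(g(H)bg(H)\big)
\]
converges strictly and defines a bounded positive map $E\to M(E)$, because the relevant translates of $\supp g$ have bounded overlap. We claim that $\Pi(E)\subset E_0$. It suffices to take $b=(\id\otimes\delta)_\psi(c)\,g'(H)$ with $c\in A\otimes D$ and $\psi,g'\in C_c(\IR)$. Write $g(H)=\int\check g(s)\lambda_s\,ds$. Then
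\begin{gather*}
\Pi(b)=\iint\check g(s)\,(\alpha_s\otimes\delta_{s+r})(c)\,m_{r,s}(H)\,dr\,ds,\\
m_{r,s}(y)=\sum_{(t,p)\in\Lambda}f(t)\psi(r-t)e^{is(y+p)}(gg')(y+p).
\end{gather*}
Each $m_{r,s}$ is the restriction of a continuous $\Lambda$-periodic function to a line. It is thus almost periodic, so $m_{r,s}(H)\in E_0$, and the claim follows.

If $b\in J_+$, then $\Pi(b)\in E_0$ annihilates $E/J$. So $\Pi(b)=0$, and $g(H)bg(H)=0$ for all $g$. Hence $J=0$.
\end{proof}

Let $(M,\beta)$ be a completion. By a \emph{correspondence} we mean a Hilbert $M_c$-module $Y$ with a unital left action of $A$ and a strongly continuous one-parameter group $W$ compatible with $\alpha$ and $\beta$.

\begin{cor}\label{transfer}
Assume \textup{(O1)} and \textup{(O2)}. Let $(M,\beta)$ be an ergodic completion and $Y\neq0$ a correspondence. Let $a_1,\dots,a_l\in A$ and $\phi_1,\dots,\phi_l\in M_*$, and let $f\neq0$ be a Schwartz function. If
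\begin{equation}\label{pos}
\operatorname{Re}\sum_j\phi_j\big(\langle W_f\eta,a_jW_f\eta\rangle\big)\geq0
\end{equation}
for all $\eta\in Y$, then $\operatorname{Re}\sum_j\phi_j(a_j)\geq0$.
\end{cor}
\begin{proof}
We show that \eqref{pos} holds in every correspondence $X$. The claim is the case $X=M_c$, $W_t=e^{ipt}\beta_t$ and $\eta=1$, where $\hat f(p)\neq0$.

Represent $M$ on $\CH_0$ so that $\phi_j=\langle\zeta,d_j\,\cdot\,\zeta\rangle$ with $d_j\in M'$. Let $N$ be the commutant of $M$ in the regular representation on $\CH=L^2(\IR,\CH_0)$. Then $E=(A\otimes N_c)\rtimes\IR$ has a natural representation $\pi_X$ on $X\otimes_{M_c}\CH$, which extends normally to $N$. Ergodicity makes $\pi_Y$ faithful on $N$. By Theorem~\ref{ideal} it is faithful on $E$.

Identify $X\otimes\CH$ with $L^2(\IR,X\otimes\CH_0)$ by sending $\eta\otimes\xi$ to $r\mapsto W_{-r}\eta\otimes\xi(r)$. The subalgebra
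\[
\mathcal K(L^2\IR)\otimes A\otimes M'\cong(A\otimes C_0(\IR)\otimes M')\rtimes\IR
\]
of $E$ then acts in the obvious way. Put $\xi(r)=(1+r^2)^{-1}\zeta$ and $k(r)=(1+r^2)\overline{f(-r)}$, and let $z=\operatorname{Re}\sum_j|k\rangle\langle k|\otimes a_j\otimes d_j\in E$. The left side of \eqref{pos} equals $\langle\eta\otimes\xi,\pi_X(z)(\eta\otimes\xi)\rangle$. If $e\in N$ projects onto $\overline{M\xi}$, then \eqref{pos} for $X$ means $e\pi_X(z)e\geq0$.

Let $g,g'\in C_c(\IR)$ take values in $[0,1]$, with $z'=g'(H)zg'(H)$ within $\eps$ of $z$. By \eqref{window} there is $y\in E$, independent of $X$, with $\pi_X(y)=g(H)e\pi_X(z')eg(H)$. Since $\pi_Y$ is faithful, $y\geq-\eps$. Now apply $\pi_X$, and let $\eps\to0$ and $g\to1$.
\end{proof}

\section{Properly infinite completions}\label{s3}

\begin{defi}
A bounded sequence of columns $x_n$ over a completion $(M,\beta)$ is \emph{dispersing} if
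\begin{itemize}[leftmargin=*]
\item $\sup_n\|\beta_t(x_n)-x_n\|\to0$ as $t\to0$;
\item for every $\phi\in M_*^+$ there are columns $x_n'$ with
\[
\phi(\row(x_n'))+\phi(\col(x_n-x_n'))\to0 .
\]
\end{itemize}
\end{defi}

The following result takes the place of property (SI).

\begin{theorem}\label{disperse}
Assume \textup{(O3)}, and let $(M,\beta)$ be an ergodic completion which is not finite. Then there are a normal state $\psi$ and a dispersing sequence with $\inf_n\psi(\col(x_n))>0$.
\end{theorem}

We keep these assumptions for the rest of the section. By ergodicity, $M$ has no nonzero finite normal trace.

\begin{nota}
Let $\CN$ be the continuous core of $M$, with trace $\Tr$ and dual flow $\theta$, so that $\Tr\circ\theta_q=e^{-q}\Tr$. Let $T$ be the operator valued weight $\CN\to M$, and write $\phi\circ T=\Tr(h_\phi\,\cdot)$ for $\phi\in M_*^+$. The projection $1_{(\eps,\infty)}(h_\phi)$ has finite trace for every $\eps>0$. The canonical extension of $\beta$ to $\CN$ is again called $\beta$. It preserves $\Tr$ and commutes with $\theta$.

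Fix a faithful normal state of the form $\psi=\frac12\int e^{-|t|}\psi_0\circ\beta_t\,dt$, and put $h=h_\psi$. Then $e^{-|t|}h\leq\beta_t(h)\leq e^{|t|}h$. Operator monotonicity of the logarithm gives
\begin{equation}\label{lip}
\|\beta_t(h^{is})-h^{is}\|\leq|st| .
\end{equation}
Let $\CP=\CN\rtimes_\beta\IR$ with its dual trace $\Tr$, and extend $\theta$ to $\CP$ by fixing $\lambda$. Put $e_n=1_{[-n,n]}(H)$. Call $z\in\CP_+$ \emph{locally compact} if for all $n$ and $\eps>0$ there is $y\in\CP_+$ with $\Tr(y)<\infty$ and $e_nze_n\leq\eps+y$. Equivalently, $\Tr((e_nze_n-\eps)_+)<\infty$ for all $n$ and $\eps>0$.
\end{nota}

\begin{lemma}\label{nocompact}
$M'\cap\CP$ contains no nonzero locally compact element.
\end{lemma}
\begin{proof}
Let $z$ be such an element. Apply Lemma~\ref{res} to $M\subset\CP$, with $d=2$, $u_{(t,s)}=\lambda_th^{is}$ and $\delta_{(p,q)}=\hat\beta_p\circ\theta_{-q}$.

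By \eqref{lip} and \eqref{window}, $\|e_nh^{is}(1-e_m)\|\to0$ as $m\to\infty$, uniformly for bounded $s$. Therefore $\Tr((e_n\gamma_k(z)e_n-\eps)_+)$ is locally bounded in $k\in\IR^4$. The function $x\mapsto\Tr((x-\eps)_+)$ is convex and weakly lower semicontinuous. So the average of $z$ over the compact group $\operatorname{span}(K)/K$ is still locally compact and nonzero. We may thus assume that $z$ is fixed by a plane $L$ on which $tp+sq=0$.

The plane contains no vector $(t,0;0,q)$ with $q\neq0$. Indeed, the corresponding automorphism would fix $e_nze_n$ and scale the finite number $\Tr((e_nze_n-\eps)_+)$, forcing $z=0$. An isotropic plane is $0\times\IR^2$, the graph of a skew-symmetric matrix, or $\ell\times\ell^\perp$ for a line $\ell$. This leaves three cases.
\begin{itemize}[leftmargin=*]
\item If $L=\IR^2\times0$, then $z\in Z(\CP)$.
\item If $\ell$ is the $s$-axis, then $z\in Z(\CN)$.
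\item If $\ell$ is not an axis, then $\delta|_{\ell^\perp}$ is a trace-scaling flow on $\CP$, and the $\lambda_t$ are eigenvectors for it. Up to reparametrization it is the dual flow for $\CP=Q\rtimes_{\ad\lambda}\IR$, where $Q$ is its fixed point algebra. The subalgebra of $Q$ generated by $M$ and $\{u_x:x\in\ell\}$ is normalized by $\lambda$ and generates $\CP$ together with $\lambda$. Hence it equals $Q$, and $z\in Q'\cap\CP$. By the Connes--Takesaki relative commutant theorem \cite{CT}, $Q'\cap\CP=Z(\CP)$.
\end{itemize}

Suppose $z\in Z(\CN)$. Apply $\int\hat\beta_p\,dp$ to the inequalities $e_1ze_1\leq\eps e_1+e_1ye_1$. This shows that $z'=\beta_f(z)$, with $f$ a Fej\'er kernel, satisfies $\Tr((z'-\eps)_+)<\infty$ in $\CN$ for all $\eps>0$. So $\CN$ has a nonzero central projection of finite trace. This gives a finite normal trace on $M$, a contradiction.

Suppose $z\in Z(\CP)$. A nonzero spectral projection $e$ of $z$ then satisfies $\Tr(ee_n)<\infty$ for all $n$. So $\Tr(e\,\cdot)$ induces a trace on $A\rtimes\IR$. By (O3) and Lemma~\ref{dual}, the normal functional $a\mapsto\Tr(e\,g(H)ag(H))$ on $M$ is tracial for every real $g\in C_c(\IR)$. It is nonzero for some $g$, which is again a contradiction.
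\end{proof}

Choose finite subgroups $G_l$ of the unitary group of $M$ whose spans increase to a weakly dense subalgebra. On $\CP$ put
\[
\Theta_l(y)=|G_l|^{-1}\sum_{u\in G_l}u^*yu,\qquad\bar\theta=\int_0^1\theta_q\,dq .
\]
Fix a normal state $\omega_1$ on $\CP$ with $\omega_1(e_1)=1$, and let
\[
\CD(n,\eps)=\{\Tr(\sigma\,\cdot):0\leq\sigma\leq\eps e_n,\ \Tr(\sigma)\leq1\}.
\]

\begin{lemma}\label{overlap}
There are $n$ and $c>0$ with the following property. For every $\eps>0$ there are $l$ and $\omega_2\in\CD(n,\eps)$ such that
\[
\omega_1(\bar\theta\Theta_l(1-y))+\omega_2(\bar\theta\Theta_l(y))\geq c\quad\text{for all }y\in\CP,\ 0\leq y\leq1.
\]
\end{lemma}
\begin{proof}
Suppose not, and choose $\eps_n$ witnessing the failure for $n$ and $c=4^{-n}$. By the minimax theorem, for each $l$ a single $y_l$ makes the left side at most $4^{-n}$ for all $\omega_2\in\CD(n,\eps_n)$. A weak cluster point $z_n$ of $(\bar\theta\Theta_l(y_l))_l$ is a positive contraction in $M'\cap\CP$. It satisfies $\omega_1(1-z_n)\leq4^{-n}$, and $\omega(z_n)\leq4^{-n}$ for $\omega\in\CD(n,\eps_n)$. The latter forces $1_{(4^{-n},1]}(e_nz_ne_n)$ to have trace less than $1/\eps_n$.

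Let $z$ be the decreasing limit of $(1+\sum_{n\leq m}n(1-z_n))^{-1}$. Jensen's inequality gives $\omega_1(z)\geq(1+\sum n4^{-n})^{-1}>0$. Moreover $z\leq z_n+1/n$ for every $n$, so $z$ is locally compact. This contradicts Lemma~\ref{nocompact}.
\end{proof}

The unitaries in $G_l$ have uncontrolled energy. We remove it by taking absolute values. Let $V_{(t,q)}=e^{q/2}\beta_t\theta_q$ be the standard unitary representation of $\IR^2$ on $L^2(\CN)$.

\begin{lemma}\label{transport}
There are $C,c'>0$ and $\rho\in L^1(\CN)_+$ such that for every $\eps>0$ there is a countable family $\eta$ in $L^2(\CN)$ with
\[
\|\eta\|_2\geq c',\qquad\col(\eta)\leq\rho,\qquad\row(\eta)\leq C\eps,\qquad\|V_x\eta-\eta\|_2^2\leq C|x|\quad(x\in\IR^2).
\]
\end{lemma}
\begin{proof}
Take $n,c,l,\omega_2$ from Lemma~\ref{overlap}. The letter $C$ denotes constants independent of $\eps$, $l$ and $\omega_2$. Let $\rho_j\in L^1(\CN)$ be the density of $\omega_j\circ\bar\theta|_\CN$. Then $\rho_2\leq C\eps$. Since $\omega_j\circ\bar\theta$ is supported under $e_n$, its orbits under $\ad\lambda$ and $\theta$ are Lipschitz with constant $2n$. The Powers--St{\o}rmer inequality gives
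\begin{equation}\label{rhoj}
\|V_x\rho_j^{1/2}-\rho_j^{1/2}\|_2^2\leq C|x| .
\end{equation}

Choose a real $\chi\in C_c^\infty(\IR)$ with $\sum_{k\in\IZ}\chi(\cdot-k)^2=1$, and put $\chi_k=\chi(H-k)$. Choose a Schwartz function $f$ with $\hat f=1$ near $\supp\chi+[-n,n]$. For $u\in G_l$ set $u_k=\int f(t)e^{-ikt}\beta_t(u)\,dt$. Then $\chi_kue_n=\chi_ku_ke_n$ by \eqref{window}. Parseval's identity, applied to the $2\pi$-periodization of $f(t)\beta_t(u)$, gives
\begin{equation}\label{pars}
\col\big((u_k)_k\big)\leq C,\qquad\col\big((e^{-ikt}\beta_t(u_k)-u_k)_k\big)\leq C|t| .
\end{equation}

Write $\chi(H)=\int\check\chi(t)\lambda_t\,dt$ and $m=\|\check\chi\|_1|\check\chi|$. Convexity gives $\chi_kQ\chi_k\leq\int m(t)\beta_{-t}(Q)\,dt$ for $Q\in\CN_+$. Define rows over $L^2(\CN)$, indexed by the Hilbert space $L^2(\IR)\otimes\ell^2(G_l)$, by
\[
X_{j,k}=\big(|G_l|^{-1/2}m(t)^{1/2}\beta_t(u_k\rho_j^{1/2})\big)_{t,u}.
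\]
Put $a_{j,k}=X_{j,k}X_{j,k}^*\in L^1(\CN)$. Let $Q_k$ be the support of $(a_{1,k}-a_{2,k})_+$, and apply Lemma~\ref{overlap} to $y=\sum_k\chi_kQ_k\chi_k$. Using Powers--St{\o}rmer once more, we get
\begin{equation}\label{fid}
\begin{split}
c&\leq\sum_k\Tr\big((1-Q_k)a_{1,k}+Q_ka_{2,k}\big)\\
&\leq\sum_k\Tr\big(a_{2,k}^{1/2}a_{1,k}^{1/2}\big)\leq\sum_k\|X_{2,k}^*X_{1,k}\|_1 .
\end{split}
\end{equation}

Form the row $S_k=(X_{1,k}\ \ X_{2,k})$, and write $|S_k|$ as a $2\times2$ block matrix $(\eta_k^{ij})$. Squaring gives
\begin{gather*}
(\eta_k^{21})^*\eta_k^{21}\leq X_{1,k}^*X_{1,k},\qquad\eta_k^{21}(\eta_k^{21})^*\leq X_{2,k}^*X_{2,k},\\
X_{2,k}^*X_{1,k}=\eta_k^{21}\eta_k^{11}+\eta_k^{22}\eta_k^{21}.
\end{gather*}
Let $\eta$ consist of all matrix entries of all $\eta_k^{21}$, with respect to an orthonormal basis. Taking partial traces and using \eqref{pars}, we get $\col(\eta)\leq C\beta_m(\rho_1)=:\rho$ and $\row(\eta)\leq C\beta_m(\rho_2)\leq C\eps$. Since $\sum_k\|S_k\|_2^2\leq C$, the Cauchy--Schwarz inequality and \eqref{fid} give $c\leq C\|\eta\|_2$.

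Finally, $\||S|-|S'|\|_2\leq\sqrt2\|S-S'\|_2$ by \cite{AY}, whose proof applies to any semifinite trace. For $x=(t,q)$, \eqref{rhoj} and \eqref{pars} therefore yield
\[
\|V_x\eta-\eta\|_2^2\leq2\sum_k\|e^{-ikt}V_xS_k-S_k\|_2^2\leq C|x| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disperse}]
\textbf{Step 1:} We first produce columns over $\CN$. Choose a nonsingular $\xi\in L^2(\CN)_+$ with $\xi^2\geq\rho$. The families from Lemma~\ref{transport} for $\eps=1/n$ have the form $\eta_n=w_n\xi$ with $\|w_n\|\leq1$. For every projection $P\in\CN$ of finite trace we have $\|Pw_n\xi\|_2^2\leq C\Tr(P)/n$, so
\begin{equation}\label{escape}
\col(Pw_n)\to0\quad\sigma\text{-weakly}.
\end{equation}
For $x=(t,q)$ we also have
\[
\|(\beta_t\theta_q(w_n)-w_n)\xi\|_2\leq\|V_x\xi-\xi\|_2+\|V_x\eta_n-\eta_n\|_2 .
\]
Average $w_n$ against a fixed probability density on $\IR^2$ which is concentrated near $0$ and has compactly supported Fourier transform. This preserves \eqref{escape}. The new $w_n$ have their $\beta$- and $\theta$-spectra in a fixed compact set, and $\|w_n\xi\|_2\geq c'/2$.

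\textbf{Step 2:} We now descend to $M$. Realize $\CN$ in $M\bar\otimes B(L^2\IR)$, with $a\in M$ acting as $r\mapsto\sigma^\psi_{-r}(a)$ and $h^{is}$ as translation. For $e\in L^1\cap L^2$ put $k_e=\int e(s)h^{is}ds$. With the usual normalization of $T$, the $(e,e')$ matrix coefficient of $y\in\CN$ is $T(k_e^*yk_{e'})$. Let $k=\exp(-(\log h)^2)$. Then $\Tr(k^2)<\infty$, $T(k^2)$ is a scalar, and $k^2=k_\zeta$ for a Gaussian $\zeta$.

For a column $w$ over $\CN$ and an orthonormal basis $(b_j)$ of $L^2[-R,R]$, define a column over $M$ by
\[
\Lambda(w)=(1\otimes1_{[-R,R]})\,w\,(1\otimes\zeta)=\big(T(k_{b_j}^*w_ik^2)\big)_{i,j}.
\]
The normal functional $y\mapsto\psi(T(k^2yk^2))$ is faithful, so it is bounded below on the elements $\col(w_n)$. The bound on their $\theta$-spectra means that the $w_n$ have uniformly finite propagation on $L^2\IR$. Hence we can fix $R$ so that $x_n=\Lambda(w_n)$ satisfies $\inf_n\psi(\col(x_n))>0$.

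On $\CN$ we have $\beta_t=\ad(U_t)\circ(\beta_t\otimes\id)$, where $U_t(r)=h^{-ir}\beta_t(h^{ir})\in M$. By \eqref{lip}, $\|U_t(r)-1\|\leq|rt|$. Together with the bound on the $\beta$-spectra, this gives $\|\beta_t(x_n)-x_n\|\leq C|t|$.

\textbf{Step 3:} Let $\phi\in M_*^+$ and $\phi'=\int_{-R}^R\phi\circ\sigma^\psi_{-r}\,dr$. The Cauchy--Schwarz inequality for $T$, followed by Parseval's identity for $(b_j)$, gives
\[
\phi(\row(\Lambda(w)))\leq T(k^2)\sum_{i,j}\phi\big(T(k_{b_j}^*w_ik^2w_i^*k_{b_j})\big)=T(k^2)\Tr\big(h_{\phi'}\row(wk)\big).
\]
Put $P=1_{(\eps,\infty)}(h_{\phi'})$ and $x_n'=\Lambda((1-P)w_n)$. Then $\phi(\row(x_n'))\leq\eps\,T(k^2)\Tr(k^2)$. By \eqref{escape}, $\phi(\col(x_n-x_n'))\to0$. Letting $\eps$ tend to zero slowly with $n$, we see that $(x_n)$ is dispersing.
\end{proof}

\section{Rokhlin-type conditions}\label{s4}

\begin{defi}
We say that $\alpha$ has \emph{Rokhlin families} if for each $p\in\IR$ there are finite columns $v_n$ over $A$ such that, in norm,
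\begin{itemize}[leftmargin=*]
\item $\col(v_n)\to1$ and $\row(v_n)\to1$;
\item $(\col+\row)([v_n,a])\to0$ for all $a\in A$;
\item $(\col+\row)(\alpha_t(v_n)-e^{ipt}v_n)\to0$ locally uniformly in $t$.
\end{itemize}
\end{defi}

\begin{theorem}\label{families}
The flow $\alpha$ is totally outer if and only if it has Rokhlin families.
\end{theorem}
\begin{proof}
Given Rokhlin families, we have $\hat\alpha_p(b)=\lim_n\sum_iv_{n,i}^*bv_{n,i}$ for $b\in A\rtimes\IR$. So all ideals are $\hat\alpha$-invariant, which gives (O2). For a trace $\sigma$, lower semicontinuity and $\row(v_n)\to1$ give $\sigma\circ\hat\alpha_p\leq\sigma$ for all $p$. This is (O3). Suppose that $\alpha_t=\ad u$ on $A$ or on a tracial GNS closure. Then $\sum_iv_{n,i}^*\alpha_t(v_{n,i})\to1$, in norm or in trace respectively. In the second case one approximates $u$ in the $2$-norm and uses both the row and the column bound. So $e^{ipt}=1$ for all $p$, and $t=0$.

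Conversely, let $\alpha$ be totally outer. Fix a compact neighborhood $U$ of $p$ and a finite self-adjoint set $\CF\subset A$ of elements with compact spectrum. Put $\Delta(v)=\sum_{a\in\CF}(\col+\row)([v,a])$. The triples $(\col(v),\row(v),\Delta(v))$, for finite columns $v$ over $A(U)$, form a convex cone. Bernstein's inequality applies to rows and columns, so it suffices to show that $(1,1,0)$ lies in the closure of this cone.

If it does not, there are self-adjoint $\phi_1,\phi_2,\phi_3\in A^*$ with $\phi_1(1)+\phi_2(1)<0$ and
\begin{equation}\label{sep}
\phi_1(v^*v)+\phi_2(vv^*)+\phi_3(\Delta(v))\geq0\quad\text{for all }v\in A(U).
\end{equation}
All arguments in \eqref{sep} have spectrum in one compact set. We may thus replace $\phi_j$ by $\phi_j\circ\alpha_g$, with $\hat g=1$ near that set. Then the $\phi_j$ are normal on a completion $(M,\beta)$ given by a regular representation. After shrinking $U$, Kaplansky's theorem extends \eqref{sep} to $M(U)$.

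Disintegrate over $Z(M)^\beta$. Multiplying $v$ by invariant central projections shows that \eqref{sep} holds on $A(U)$ in almost every fibre. So we may assume that the completion is ergodic and, shrinking $U$ again, that \eqref{sep} holds on $M(U)$. Fix a Schwartz function $f$ with $\supp\hat f\subset U$ and $\hat f(p)=1$.

If $M$ is finite, insert $v=\beta_f(u_n)$ with $u_n$ from Proposition~\ref{finite}. In the limit we get $\phi_1(1)+\phi_2(1)\geq0$, a contradiction.

Suppose that $M$ is not finite. The form
\[
q(v)=\phi_1(v^*v)+\sum_{a\in\CF}\phi_3([v,a]^*[v,a])
\]
can be written as a finite sum $\sum_j\psi_j(v^*a_jv)$, with $a_j\in A$ and $\psi_j\in M_*$. Here $\sum_j\psi_j(a_j)=q(1)=\phi_1(1)$. Extend $q$ additively to columns. By \eqref{sep} there is $\phi\in M_*^+$ with $|q(v)|\leq\phi(\col(v))$ and $q(v)\geq-\phi(\row(v))$ for all columns over $M(U)$. With \eqref{convex} it follows that $\liminf_nq(\beta_f(x_n))\geq0$ for every dispersing sequence.

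The dispersing sequences form a $\beta$-invariant $A$-$M_c$-bimodule. Equip it with the inner product $\lim_{n\to\omega}\sum_ix_{n,i}^*y_{n,i}\in M_c$, a $\sigma$-weak limit along a free ultrafilter. Its separated completion is a correspondence, which is nonzero by Theorem~\ref{disperse} and satisfies \eqref{pos} for the $\psi_j$. Corollary~\ref{transfer} gives $\phi_1(1)\geq0$. Replacing $v$ by $v^*$ and $U$ by $-U$ gives $\phi_2(1)\geq0$. This is again a contradiction.
\end{proof}

\begin{nota}
Let $\ell_i,\ell_i',\ell_i''$, for $i\geq1$, be the generating isometries of a copy of $\mathcal O_\infty$. Put $c_i=\ell_i+\ell_i'^*$ and $s_i=\ell_i''+\ell_i''^*$. Let $\CS$ be the unital \cstar-algebra generated by all $c_i$ and $s_i$, and let $\CC\subset\CS$ be generated by $1$, $c_1$ and all $s_i$. Both are generated by free semicircular families. They are exact, and the vacuum state is a faithful trace $\tau$ on them. Let $\gamma$ be the circle action on $\CC$ with $\gamma_z(c_1)=zc_1$ and $\gamma_z(s_i)=s_i$. Put $\CC_1=\{x\in\CC:\gamma_z(x)=zx\text{ for all }z\}$.
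\end{nota}

\begin{lemma}\label{model}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every $\eps>0$ there are contractions $y_0,y_1\in\CC_1\otimes\CZ$ with $\|[y_j,y_j^*]\|<\eps$ and $\|y_0^*y_0+y_1^*y_1-1\|<\eps$.
\item There are contractions $y_n\in\CC_1\otimes\CW$ with $[y_n,b]\to0$, $y_n^*y_nb\to b$ and $y_ny_n^*b\to b$ for all $b\in1\otimes\CW$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose Haar unitaries $u_i\in\cstar(1,s_i)$. By freeness, $\frac1n\sum_{i\leq n}u_ixu_i^*\to\tau(x)$ in norm for all $x\in\CC$. So $\CC^\gamma$ is simple and monotracial. Since $\CC_1\neq0$, the same is true of the exact algebra
\[
L=\begin{pmatrix}\CC^\gamma&\CC_1^*\\ \CC_1&\CC^\gamma\end{pmatrix}\subset M_2(\CC).
\]
Its trace gives the value $1/2$ to both $e_{11}$ and $e_{22}$.

(i) The algebra $L\otimes\CZ$ has strict comparison and stable rank one \cite{R04}. Let $b\in\CZ_+$ have spectrum $[0,1]$. For every $t\in[0,1)$, the purely positive elements $e_{11}\otimes(b-t)_+$ and $e_{22}\otimes(b-t)_+$ have equal rank, so they are Cuntz equivalent. In stable rank one this makes $e_{11}\otimes b$ and $e_{22}\otimes b$ approximately unitarily equivalent \cite{CiE}. If $w$ is an implementing unitary, the entry $y$ of $e_{22}w(e_{11}\otimes b^{1/2})$ satisfies $y^*y\approx b\approx yy^*$. Apply this to $b$ and to $1-b$.

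(ii) The algebra $L\otimes\CW$ is simple, exact, finite and $\CZ$-stable, so it has stable rank one \cite{FLL}. Two $*$-homomorphisms from $\CW$ into such an algebra are approximately unitarily equivalent if they agree on traces; see \cite{Ro12,RS}. Apply this to $b\mapsto e_{11}\otimes b$ and $b\mapsto e_{22}\otimes b$. Let $y_n$ be the lower left entries of the implementing unitaries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (i) and fix $p$. Take Rokhlin families $v_n$ from Theorem~\ref{families}. In the sequence algebra of $A\otimes\mathcal O_\infty$, the elements
\[
\Big(\sum_iv_{n,i}\otimes\ell_i\Big)_n,\qquad\Big(\sum_iv_{n,i}^*\otimes\ell_i'\Big)_n,\qquad1\otimes\ell_j''\quad(j\geq1)
\]
are isometries with orthogonal ranges, and they commute with $A$. Send $\ell_1,\ell_1',\ell_j''$ to these and restrict to $\CC$. Since $c_1$ goes to $(\sum_iv_{n,i}\otimes c_i)_n$, we obtain a unital $*$-homomorphism from $\CC$ to the equicontinuous part of $(A\otimes\CS)_\infty\cap A'$. It intertwines $\gamma_{e^{ipt}}$ with $\alpha_t\otimes\id$.

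Apply it to the elements of Lemma~\ref{model}(i). We obtain two contractions in $A\otimes\CS\otimes\CZ$ satisfying the same inequalities. They almost commute with a given finite subset of $A$, and they are approximate $p$-eigenvectors, uniformly for $|t|\leq1$. We may take them in the algebraic tensor product.

The algebra $\CZ$ is selfless \cite{Ro25,Oz25}, so the reduced free product of infinitely many copies of $\CZ$ embeds unitally into $\CZ_\omega$. In particular $\CS$ does. As $A\otimes\CZ$ is nuclear, we get elements with the same properties in $A\otimes\CZ\otimes\CZ$. Placing the last two factors far out in $\CZ^{\otimes\infty}\cong\CZ$ proves (iii). The same argument with Lemma~\ref{model}(ii) gives a unitary $p$-eigenvector in $F_{\alpha\otimes\id}(A\otimes\CZ^{\otimes\infty}\otimes\CW)$. Since $\CZ\otimes\CW\cong\CW$, this proves (iv).

Clearly (iii) implies (ii). Assume (ii) or (iv). Approximate the terms of the sequences representing the eigenvectors by finite sums $x=\sum v_i\otimes d_i$, with the $d_i$ orthonormal for the tracial state $\tau$ of $\CZ$ or $\CW$. In case (iv), first multiply by a positive contraction $e\in\CW$ with $\tau(e^2)$ close to one. Then $\col(v)=(\id\otimes\tau)(x^*x)$ and $\row(v)=(\id\otimes\tau)(xx^*)$. The same identities hold for $[v,a]$ and for $\alpha_t(v)-e^{ipt}v$. Concatenating over the finitely many eigenvectors yields Rokhlin families, so (i) holds by Theorem~\ref{families}.
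\end{proof}

\section{Classification of totally outer flows}\label{s5}

\begin{proof}[Proof of Theorem~\ref{class}]
The tracial states of $A\otimes\CW$ are those of $A$, so the condition is necessary. The algebras $A\otimes\CW$ and $B\otimes\CW$ are simple, stably projectionless and $KK$-contractible, and they have finite nuclear dimension \cite{CE}. Such algebras are classified by their scaled trace cones \cite{EGLN}. By \cite[Theorem C]{Sz21}, two Rokhlin flows on such an algebra are cocycle conjugate when the flows on the scaled trace cone are affinely conjugate. An affine conjugacy between $T(A)$ and $T(B)$ provides both identifications. Theorem~\ref{main} provides the Rokhlin property.
\end{proof}

We finish by showing that $\id_\CZ$ is needed in Theorem~\ref{main}. The line bundles and maps below are adapted from R{\o}rdam \cite{R03}.

\begin{example}\label{ex}
There is a totally outer flow on a unital Kirchberg algebra with infinite Rokhlin dimension. In particular, it is not equivariantly $\CZ$-stable.
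\end{example}
\begin{proof}
Let $X=(S^2)^\IN$. For finite $I\subset\IN$, let $L_I$ be the tensor product of the Hopf bundles over the coordinates in $I$. Fix an injection $\nu\colon\IN^2\to\IN\setminus\{1\}$ and a dense sequence $(z_j,\mu_j)$ in $X\times\IR$. Define $h_j\colon X\to X$ by $h_j(x)_i=z_{j,i}$ for $i\leq j$ and $h_j(x)_i=x_{\nu(j,i)}$ for $i>j$. Let $E_j$ be the module of sections of $L_{\nu(\{j\}\times\{1,\dots,j\})}$, with $C(X)$ acting on the left through $h_j$.

Let $D$ be the Toeplitz algebra of $\bigoplus_jE_j$, which is nuclear. Give it the flow multiplying $E_j$ by $e^{i\mu_jt}$. On $A=D\otimes M_{2^\infty}$, let $\alpha$ be the product of this flow with $\bigotimes_{k\geq0}\ad\operatorname{diag}(1,e^{i2^kt})$.

Let $(T_{j,k})_k$ be the creation operators of a finite Parseval frame of $E_j$. Put $\Phi_j(b)=\sum_kT_{j,k}^*bT_{j,k}$ and $P_j=\sum_kT_{j,k}T_{j,k}^*$. The maps $\Phi_j$ are unital, and the $P_j$ are orthogonal invariant projections. Let $\phi_x$ be the vacuum state at $x\in X$. If $(z_j,\mu_j)\to(x,\mu)$ along a subsequence, then checking on words gives
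\[
\Phi_j(a)\to\phi_x(a),\qquad\Phi_j(ag(H))\to\phi_x(a)g(H+\mu)\qquad(a\in D).
\]
The limit states have jointly faithful GNS representations. So $D$ and $D\rtimes\IR$ are simple, and so is $A\rtimes\IR=\varinjlim M_{2^k}(D\rtimes\IR)$.

A tracial state on $D$ would take the value one on every $P_j$. So $A$ is traceless and $\CZ$-stable, hence a Kirchberg algebra \cite{R04}. Similarly, a trace $\sigma$ on $A\rtimes\IR$ satisfies $\sigma(g(H))\geq\sum_j\sigma(g(H+\mu_j))$ for $g\in C_c(\IR)_+$, which forces $\sigma=0$. If $\alpha_t=\ad u$, then $\Phi_j(u)=e^{i\mu_jt}u$. Thus $e^{i\mu t}u=1\otimes(\phi_x\otimes\id)(u)$ for all $\mu$, and $t=0$. Hence $\alpha$ is totally outer.

The Fock module of $D$ is $F=\bigoplus_wL_{I_w}$, summed over finite words, where $I_\emptyset=\emptyset$ and $I_{wj}=\nu(\{j\}\times(I_w\cup\{1,\dots,j\}))$. The rule $r(\emptyset)=1$, $r(wj)=\nu(j,r(w))$ gives distinct representatives $r(w)\in I_w$ for $w\neq\emptyset$. So every finite sum of the bundles $L_{I_w}$ over distinct nonempty words has nonzero top Chern class. It follows that $F$ has no two pointwise linearly independent sections.

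Suppose that $\dimrok(\alpha)<\infty$. Then $A\rtimes\IR$ has finite nuclear dimension \cite{HSWW}. Being simple and traceless, it is purely infinite \cite{WZ}. It acts on $F\otimes\ell^2(\IN_0)$, where $H$ equals $\mu_w+m$ on $L_{I_w}\otimes\delta_m$, and $\mu_w$ is the sum of the $\mu_j$ along $w$. Take a real $g\in C_c(-\frac12,\frac12)$ with $g(0)=1$, and choose $x_1,x_2\in A\rtimes\IR$ with $x_i^*g(H)^2x_j\approx\delta_{ij}g(H)^2$. Applying $g(H)x_i$ to the vacuum gives two almost orthonormal sections. They lie in the summands with $|\mu_w+m|<\frac12$, among which each word occurs at most once. This contradicts the previous paragraph.
\end{proof}

\end{document}
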